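\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbf A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ov}{\overline}
\newcommand{\Sch}{i\partial_t+\Delta}

\begin{document}

\title[A subexponential bound for cubic NLS on $\R^2$]{A subexponential space-time bound for the cubic nonlinear Schr\"odinger equation on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

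\begin{abstract}
We prove that every solution of the defocusing cubic nonlinear Schr\"odinger equation on $\R^2$ with mass at most $M$ has space-time $L^4$ norm at most $\exp\exp(C(\log M)^{3/4})$. This is $O(\exp(M^\alpha))$ for every $\alpha>0$. The data are arbitrary in $L^2$. Dodson's theorem bounds the same norm by an unspecified function of the mass. Our proof is an induction in which each step multiplies the mass by a large factor. It combines an interaction Morawetz estimate for linear equations with a potential, a randomized frequency localization, and a count of the radiation that a solution must emit in order to concentrate.
\end{abstract}
\maketitle

\section{Introduction}

We consider the defocusing initial value problem
\begin{equation}\label{nls}
\left\{\begin{array}{ll}
iu_t+\Delta u=|u|^2u, & x\in\R^2,\ t\in\R,\\
u(0)=u_0\in L^2(\R^2).
\end{array}\right.
\end{equation}
The mass $\|u(t)\|_{L^2}^2$ is conserved and is invariant under the scaling of the equation. For $H^1$ data the energy $\int\frac12|\nabla u|^2+\frac14|u|^4$ is conserved as well. The local theory \cite{caz} gives a unique maximal solution, and shows that it is global and scatters if its $L^4_{t,x}$ norm is finite.

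Global well-posedness below $H^1$ was first proved by Bourgain \cite{b98}, in $H^s$ for $s>\frac35$. The $I$-method gave $s>\frac47$ \cite{ckstt1}. Fang and Grillakis \cite{fg} reached $s\ge\frac12$ by adding a planar version of the interaction Morawetz estimate of \cite{ckstt2}. Colliander, Grillakis and Tzirakis \cite{cgt} proved such an estimate for the smoothed solution $Iu$. They obtained global well-posedness for $s>\frac25$, with an $H^s$ bound polynomial in time, as a step toward a global $L^4_{t,x}$ bound for $L^2$ data.

That bound was proved by Killip, Tao and Visan \cite{ktv} for radial data, and by Dodson \cite{dod} in general. The regularity cannot be lowered, since \eqref{nls} is ill-posed in $H^s$ for $s<0$ \cite{cct}. What remains is the size of the bound. Dodson excludes a minimal counterexample by compactness, so his bound is an unspecified function of the mass. Wang \cite{wang} recently gave a direct proof of global well-posedness and scattering in $L^2$, but his theorem also contains no explicit bound. We know of none in the literature for general large data. Our main result is the following.

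\begin{thm}\label{main}
There is an absolute constant $C$ such that, if $M\ge3$ and $\|u_0\|_{L^2}^2\le M$, then the solution of \eqref{nls} is global and
$$\|u\|_{L^4(\R\times\R^2)}\le\exp\exp\big(C(\log M)^{3/4}\big).$$
In particular $\|u\|_{L^4(\R\times\R^2)}\le C_\alpha\exp(M^\alpha)$ for every $\alpha>0$.
\end{thm}

\begin{rem}
The proof does not use \cite{dod} or \cite{wang}. For $0<s<1$, the usual persistence of regularity argument bounds $\sup_t\|u(t)\|_{H^s}$ by $C_s\exp(C_s\|u\|^4_{L^4})\|u_0\|_{H^s}$. Thus the growing bound of \cite{cgt} is replaced by an explicit one that is uniform in time. One would most like a bound polynomial in $M$. We neither prove nor disprove such a bound; see Section \ref{comments}.
\end{rem}

We now describe the proof. The statement carried by the induction is that a solution does not concentrate if the free evolution of its data is very far from concentrating. Suppose this holds for mass $m$ and fails for mass $km$. At a suitable frequency scale the data consist of a few tight clusters, together with a background that has mass much less than $m$ in each ball. The part of the solution in a frequency region of mass at most $m$ solves \eqref{nls} with a controlled forcing term, so the induction hypothesis applies to it. We deduce that the background has no effect on the clusters, unless the solution emits radiation at many separate times. Without the background, each cluster almost conserves its own energy, which is too small to allow concentration. Hence concentration is preceded by many emissions of radiation, each accompanied by a slightly weaker concentration. Iterating, we find more radiation than the mass allows.

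Several tools are borrowed. The Morawetz identity is that of Planchon and Vega \cite{pv}; the resulting correlation estimate was found independently in \cite{cgt2}. Its use for long-time bilinear estimates goes back to \cite{dod}. It is applied to linear flows and their translates by Ifrim and Tataru \cite{it}, and is combined with a modified energy in \cite{wang}. Induction on a conserved quantity is due to Bourgain \cite{b99}. Comparing a solution with the free evolutions from both ends of an interval follows Tao \cite{tao05}. Random translation of a grid is a familiar device in harmonic analysis \cite{ntv}.

Section 2 contains notation and linear estimates, and Section 3 sets up the induction. Section 4 contains the Morawetz and energy estimates. Section 5 treats frequency regions of small mass. In Section 6 we complete the induction and prove Theorem \ref{main}.

\section{Notation and linear estimates}

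We may assume that $M$ exceeds a large absolute constant. We write $A\lesssim B$ for $A\le CB$ and $A\la B$ for $A\le M^CB$, with $C$ absolute. We fix
$$\delta=M^{-C_0},\qquad \eps=\delta^{200},$$
where $C_0$ is a large absolute constant. The exponent implicit in $\la$ never depends on $C_0$.

Functions are defined on $I\times\R^2$, where $I=[a,b]$ is compact. We write $\|f\|_{p,r}$ for the $L^p_tL^r_x$ norm and $\|f\|_p=\|f\|_{p,p}$. The notation $\|\cdot\|_{L^r}$ is kept for functions of $x$ alone or $t$ alone. The Fourier transform in $x$ is unitary, $D=-i\nabla$, and $f^y(t,x)=f(t,x-y)$. If the kernel of $\chi(D)$ is a finite measure $\check\chi$, then $\chi(D)f=\int f^y\,d\check\chi(y)$. Estimates that are uniform under translations therefore pass to $\chi(D)f$, at the cost of the total variation $\|\check\chi\|$. We use this freely, in particular for derivatives of band-limited functions.

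Let $0\le\varphi\le1$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $P_{\le N}=\varphi(D/N)$ and $P_{>N}=1-P_{\le N}$. Define
$$\|f\|_{X_\lambda}^2=\int_I\int\min(|\xi|/\lambda,1)|\hat f(t,\xi)|^2d\xi\,dt,\qquad
[f]_\tau=\sup_{E\subset I,\ |E|\le\tau}\|1_Ef\|_4 .$$
We write $X=X_1$, $[f]=[f]_1$ and $Y=L^2_t\dot H^{1/2}_x$, and $X^*$ is the dual of $X$. The scaling $u\mapsto\lambda^{-1}u(t/\lambda^2,x/\lambda)$, $V\mapsto\lambda^{-2}V(t/\lambda^2,x/\lambda)$ preserves the mass, $\|u\|_4$ and $\|V\|_2$. It turns $\|V\|_{X_\lambda}$ and $[u]_{\lambda^{-2}}$ into $\|V\|_X$ and $[u]$. Clearly
\begin{equation}\label{bracket}
[f]_{K\tau}\le2K^{1/4}[f]_\tau\quad(K\ge1),\qquad [f]_\tau\le\tau^{1/8}\|f\|_{8,4}.
\end{equation}
If $[f]_\tau<1$, the set where $\|f(t)\|_{L^4}^4>1/\tau$ has measure at most $\tau$.

Let $u$ have mass at most $M$, and let $n(t)$ be the spatial part of the $X$ norm of $|u|^2$. Splitting at frequency $N\le1$ gives $\|u(t)\|_{L^4}^2\lesssim NM+N^{-1/2}n(t)$. Hence
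\begin{equation}\label{density}
\|u(t)\|_{L^4}^2\lesssim n(t)+M^{1/3}n(t)^{2/3}.
\end{equation}
By H\"older's inequality we obtain the $\frac13$ power of time that appears in \cite{cgt}:
\begin{equation}\label{third}
\||u|^2\|_X\le2\delta\quad\Longrightarrow\quad[u]_\tau^4\le M^{-16}\tau^{1/3}\quad(\tau\ge1).
\end{equation}

Put $F(u)=|u|^2u$ and
$$\cL_sv(t)=e^{i(t-s)\Delta}v(s),\qquad \cD_sG(t)=-i\int_s^te^{i(t-t')\Delta}G(t')\,dt',$$
omitting $s$ when $s=a$. Let $\|v\|_\cS=\|v(a)\|_{L^2}+\|(\Sch)v\|_{4/3}$. We use the Strichartz estimates \cite{caz} for pairs with $\frac1p+\frac1r=\frac12$, $p>2$. Besides fixed pairs we need the pair $(p_M,M)$. Its Hardy--Littlewood--Sobolev constant is $O(M)$. So, by the $TT^*$ argument and the Christ--Kiselev lemma \cite{ck}, all Strichartz estimates involving $(p_M,M)$ and $(4,4)$ have constants $\la1$.

The $L^{4/3}\to L^4$ dispersive estimate and fractional integration give, as in \cite{kato},
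\begin{equation}\label{exotic}
\|\cD G\|_{8,4}\lesssim\|G\|_{8/5,4/3},\qquad \|\cD G\|_{3,4}\lesssim\|G\|_{6/5,4/3}.
\end{equation}
In particular
\begin{equation}\label{low}
\sup_t\|f(t)\|_{L^4}^4\le1/\tau\quad\Longrightarrow\quad\|\cD F(f)\|_{8,4}\lesssim\tau^{-1/8}\|f\|_4^{5/2}.
\end{equation}

Potentials $V$ are always real and in $L^2(I\times\R^2)$. A \emph{$V$-wave} is a solution of $(\Sch-V)v=0$ in $C_tL^2_x\cap L^4_{t,x}$, and a \emph{free wave} is a $0$-wave. The mass of a $V$-wave is conserved. Dividing $I$ into intervals on which $V$ is small therefore gives $\|v\|_4^2\lesssim(1+\|V\|_2)\|v(a)\|_{L^2}^2$. By duality and \cite{ck}, for general $v$,
\begin{equation}\label{pot}
\|v\|_\cS\lesssim(1+\|V\|_2)^2\big(\|v(a)\|_{L^2}+\|(\Sch-V)v\|_{4/3}\big).
\end{equation}

\begin{lem}\label{restr}
If $\|g\|_\cS,\|g'\|_\cS\le1$, then $\|P_{>N}(g\ov{g'})\|_2\lesssim[g]_{N^{-2}}^{1/5}$.
\end{lem}
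\begin{proof}
By scaling let $N=1$. Tao's theorem \cite{tao03} states that $\|ff'\|_p\lesssim K^{2-4/p}$ for $p>\frac53$, when $f,f'$ are free waves of unit mass with frequencies in squares of side $cK$ at distance $\sim K$. Take $p=\frac74$ and apply Bernstein's inequality to $f\ov{f'}$. This gives $\|f\ov{f'}\|_{7/4,2}\lesssim K^{-1/7}$. Sum over pairs of squares and dyadic $K\gtrsim1$, and apply \cite{ck} in each factor. We find that $n(t)=\|P_{>1}(g\ov{g'})(t)\|_{L^2}$ is bounded in $L^{7/4}$. Splitting according to whether $n\le\theta$ gives $\|n\|_{L^2}\lesssim\theta^{1/8}+\theta^{-7/16}[g]$ for $\theta\le1$. Now optimize in $\theta$.
\end{proof}

\begin{lem}\label{slow}
Let $z$ be a $V$-wave. Suppose $\|1_EV\|_2\le c$ whenever $|E|\le\tau'$, where $c$ is a small absolute constant. Then for $\tau\le\tau'$,
$$[z]_\tau\lesssim[\cL z]_{\tau'}+(1+\|V\|_2)^2(\tau/\tau')^{1/8}\|z(a)\|_{L^2}.$$
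\end{lem}
\begin{proof}
The set $E=\{t:\|V(t)\|_{L^2}^2>1/\tau'\}$ has measure at most $\tau'$. For $d=z-\cL z$ we have
$$d-\cD(1_EVd)=\cD(1_EV\cL z)+\cD(1_{E^c}Vz).$$
The operator on the left is invertible by a Neumann series on $L^4_{t,x}$, and by \eqref{exotic} also on $L^8_tL^4_x$. Estimate the first term on the right in the former space and the second in the latter, using $\|1_{E^c}V\|_{8/3,2}\le\tau'^{-1/8}\|V\|_2^{3/4}$. Then apply \eqref{bracket}.
\end{proof}

\begin{lem}\label{good}
Suppose $v$ has mass at most $M$ at all times, and $\beta(t)=\|(\Sch)v(t)\|_{L^1}$ satisfies $\|\beta\|_{L^2+L^3}\le B$. Then every subinterval of length $\sigma\ge1$ contains a time $s$ such that, whenever $s_0\le s\le s_1$,
$$[1_{t>s}(\cL_sv-\cL_{s_0}v)]+[1_{t<s}(\cL_sv-\cL_{s_1}v)]\lesssim M^{1/4}B^{1/2}\sigma^{-1/8}.$$
If $\|\beta\|_{L^2}\le B$, the same holds for $[\,\cdot\,]_\tau$ and intervals of length $\sigma\tau$, for any $\tau>0$.
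\end{lem}
\begin{proof}
Averages of $\beta$ over intervals of length $l\ge\sigma$ are $O(Bl^{-1/3})$. By the maximal inequality we can choose $s$ so that all averages centered at $s$ are $O(B\sigma^{-1/3})$. If $d$ is either difference, the $L^1\to L^\infty$ dispersive estimate gives
$$\|d(t)\|_{L^\infty}\lesssim B\sigma^{-1/3}\log(2+\sigma/|t-s|)$$
on the relevant side of $s$. Now integrate $\|d(t)\|_{L^4}^4\le4M\|d(t)\|_{L^\infty}^2$ over a set of measure at most one. The last claim follows by scaling.
\end{proof}

\section{The induction on mass}

\begin{defn}
A pair $(u,V)$ is an \emph{$\eta$-solution} if $u$ is a $V$-wave, $\|V\|_2\le e^M$, and $\|V-|u|^2\|_2\le\eta$. A free wave is \emph{$\kappa$-diffuse} on $J$ if it is a sum $g+h$ of free waves with $[1_Jg]\le\kappa$ and $\|h\|_{\infty,2}\le\eps$.

For $M^{-1}\le m\le M$ and $T\ge\eps^{-1}$, let $\A(m,T)$ be the following statement: if $(u,V)$ is a $T^{-1}$-solution of mass at most $m$ on an interval $I$, and $\cL u$ is $T^{-1}$-diffuse on $I$, then $\|V\|_X<\delta$.
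\end{defn}

By \eqref{third}, the conclusion implies $[u]\le M^{-4}$. We also use rescaled and time-reversed forms of $\A(m,T)$.

\begin{lem}\label{base}
$\A(M^{-1},\eps^{-1})$ holds.
\end{lem}
\begin{proof}
From $\|V\|_2\le\eps+CM^{-1}(1+\|V\|_2)$ we get $\|V\|_2\lesssim M^{-1}$. Let $z$ be the $V$-wave with data $g(a)$, so that $\|u-z\|_4\lesssim\eps$. Lemma \ref{slow} with $\tau'=\eps^{-2}$ gives $[z]\lesssim\eps^{1/4}$. Splitting at frequency $\eps^{1/4}$ and using Lemma \ref{restr}, we get $\||z|^2\|_X\lesssim\eps^{1/40}=\delta^5$.
\end{proof}

\begin{prop}\label{count}
If $\A(m,T)$ holds, every $T^{-1}$-solution of mass at most $m$ satisfies $\|V\|_2\le T^C$.
\end{prop}
\begin{proof}
Let $S=1+\|V\|_2^2$, so that $\|Vu\|_{2,1}\le(MS)^{1/2}$. Divide $I$ into $T^C$ intervals $J$ on which $\cL_au$ and $\cL_bu$ have $L^4$ norm at most $1/(2T)$. Rescale one of them to have length $2\sigma$, where $\sigma=T^CS^2$. By Lemma \ref{good}, its left half contains a time $s$ such that $\cL_su$ is $T^{-1}$-diffuse on $J\cap[s,\infty)$. By $\A(m,T)$ and \eqref{third}, the integral of $|u|^4$ over the right half is at most $\sigma^{1/3}$. Reversing time gives the same for the left half. Hence $S\le T^CS^{2/3}$.
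\end{proof}

\begin{lem}\label{approx}
Let $(\Sch)v=F(v)+e$, put $V=|v|^2$, and let $u$ be the $V$-wave with $u(a)=v(a)$. If $\|\cD e\|_4\le1$, then
$$\|u-v\|_4+\|V-|u|^2\|_2\lesssim(1+\|v\|_4)^C\|\cD e\|_4.$$
Suppose also that $\A(m,T)$ holds with $T\le e^{\sqrt M}$, that $\|v(a)\|_{L^2}^2\le m$, and that $\|\cD e\|_4\le T^{-C'}$ with $C'$ large. Then $\|v\|_4\le T^C$.
\end{lem}
\begin{proof}
The function $d=v-u-\cD e$ has zero data and solves $(\Sch-V)d=V\cD e$, so \eqref{pot} gives the first claim. The second follows from the first, Proposition \ref{count}, and continuity in the right endpoint.
\end{proof}

\section{The interaction Morawetz estimate with a potential}

\subsection{The identity}
Let $(\Sch-V_n)f_n=G_n$ for $n=1,2$, with $f_n\in C_tH^\infty_x$. Put $j(f)=\operatorname{Im}(\bar f\nabla f)$ and
$$\mathcal M(t)=\iint\frac{x-x'}{|x-x'|}\cdot\Big(j(f_1)(x)|f_2(x')|^2-|f_1(x)|^2j(f_2)(x')\Big)dx\,dx'.$$
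The local conservation laws for mass and momentum give, as in \cite[Theorem 2.3]{pv},
\begin{multline}\label{mor}
\mathcal M(b)-\mathcal M(a)=2Q(f_1,f_2)+\mathrm{Err}\\
-\int_I\iint\frac{x-x'}{|x-x'|}\cdot\big(\nabla V_1(x)-\nabla V_2(x')\big)|f_1(x)|^2|f_2(x')|^2 .
\end{multline}
Here, with $\mathcal H(y)$ the Hessian of $|y|$,
$$Q(f_1,f_2)=\int_I\iint\mathcal H(y)\nabla(f_1\ov{f_2^y})\cdot\ov{\nabla(f_1\ov{f_2^y})}\,dx\,dy\,dt .$$
The term $\mathrm{Err}$ is a linear combination of integrals $\iint\mathbf n\,\partial^\alpha G_1\ov{\partial^\beta f_1}$ with $|\alpha|+|\beta|\le1$, their conjugates, and the same with the indices exchanged. Each $\mathbf n$ is the convolution of a component of $x/|x|$ with $|f_2|^2$ or with a component of $j(f_2)$.

By the fractional Hardy inequality, multiplication by $x/|x|$ is bounded on $\dot H^{1/2}(\R^2)$. So multiplication by $\mathbf n$ is bounded there by the $L^1$ norm of the corresponding density, up to a constant.

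We have two lower bounds. For every ball $B$ of radius $R$,
\begin{equation}\label{lower}
\|f_1\ov{f_2}\|_Y^2\lesssim Q(f_1,f_2),\qquad \frac1R\int_B\|\nabla(f_1\ov{f_2^y})\|_2^2\,dy\lesssim\sup_yQ(f_1,f_2^y).
\end{equation}
For the first, write $|y|=c\int_{S^1}|y\cdot\omega|\,d\omega$. On $x\cdot\omega=x'\cdot\omega=s$, the function $\partial_\omega f_1(x)\ov{f_2(x')}+f_1(x)\ov{\partial_\omega f_2(x')}$ is a kernel of rank at most two. So its Hilbert--Schmidt norm controls its trace. That trace is the $s$-derivative of the Radon transform of $f_1\ov{f_2}$, and Plancherel's theorem gives the bound. The second bound holds because the average of $\mathcal H(y-y')$ over $y'\in2B$ is at least $c/R$ times the identity for $y\in B$.

\subsection{Bilinear estimates}
Call $V$ \emph{admissible} if $\|V\|_2\le e^M$ and $\|V\|_X\le\delta$. This is preserved by translations and Galilean transformations.

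Let $U(t,s)$ be the propagator of $V$. For right-continuous $v$, let $\|v\|_{\cV(V)}$ be the sum of $\|v\|_{\infty,2}$ and the $2$-variation of $t\mapsto U(a,t)v(t)$ in $L^2$. A $U^p$ atom is a function $\sum1_{[t_n,t_{n+1})}v_n$, where the $v_n$ are $V$-waves and $\sum\|v_n\|_{\infty,2}^p\le1$. Testing against $U^2$ atoms gives
\begin{equation}\label{dual}
\|v\|_{\cV(V)}\lesssim\|v(a)\|_{L^2}+\sup_{\|\psi\|_{\cV(V)}\le1}\Big|\iint(\Sch-V)v\cdot\bar\psi\Big| .
\end{equation}

By \cite[Proposition 2.5]{hhk}, if $\|v\|_{\cV(V)}\le1$ and $K\ge1$, then $v=v_1+v_2$ with atomic norms $\|v_1\|_{U^2}\lesssim K$ and $\|v_2\|_{U^4}\lesssim e^{-K}$. For admissible $V$ it follows that $\|v\|_4\le e^M$.

Taking $K=10M$ also gives a \emph{transfer principle} for admissible potentials. Suppose a Hilbert space valued bilinear expression acts at each fixed time and is bounded on $L^4_x\times L^4_x$. If its $L^2_t$ norm is at most $B$ for waves of unit mass, then it is at most $CM^2B+e^{-M}$ for functions of unit $\cV$ norm.

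\begin{prop}\label{bil}
Let $V,V'$ be admissible and $\|v\|_{\cV(V)},\|w\|_{\cV(V')}\le1$. Then
\begin{equation}\label{bil1}
\|v\bar w\|_X\la1,
\end{equation}
and for $0<\rho\le N$,
\begin{equation}\label{bil2}
\|P_{>N}(v\bar w)\|_2^2\la\frac\rho N+\frac\rho{N^2}+(1+\rho^{-1})\sup_y\|P_{>\rho}(w\ov{w^y})\|_2+e^{-M}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} First let $V,V'$ have frequencies in $|\xi|\le2$, and let $v,w$ be waves of unit mass. Take a smooth partition of unity $\chi_l=\chi_0(\cdot-l)$, $l\in\Z^2$, with $\chi_0$ supported in the unit ball. Write $f_l=\chi_l(D)f$. Then
$$(\Sch-V)v_l=\sum_{|n-l|\le4}\int(V^y-V)v_n^y\,d\check\chi_l(y),\qquad \|V^y-V\|_{L^2_t\dot H^{-1/2}_x}\lesssim\delta|y| .$$
Let $B_l$ and $\mathfrak m_l$ be the suprema of $Q(f_n,f'_{n'})^{1/2}$ and of $\|f_n\|_{\infty,2}^2$, respectively. The suprema run over translates $f,f'$ of $v$ or $w$, and over $|n-l|,|n'-l|\le10$. Let $\mathfrak m_l^0$ be the analogue of $\mathfrak m_l$ at time $a$, and put $B_l^*=\sum_{|n-l|\le10}B_n$.

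Apply \eqref{mor} after a Galilean transformation that moves $l$ to the origin. All factors then have bounded frequencies, so derivatives are harmless. In each error term put the potential factor in $L^2_t\dot H^{-1/2}_x$ and the rest in $Y$. Treat the mass identity in the same way. By \eqref{lower},
$$B_l^2\lesssim\mathfrak m_l^2+\delta\,\mathfrak m_lB_l^*,\qquad\mathfrak m_l\lesssim\mathfrak m_l^0+\delta B_l^*.$$
Thus $B_l\lesssim\mathfrak m_l^0+\delta B_l^*$. The sum $\sum B_l$ is finite, because $B_l\lesssim|I|^{1/2}\mathfrak m_l$ and $V,V'\in L^1_tL^\infty_x$. Hence $\sum B_l\lesssim1$.

The same argument applies after rescaling any frequency $K\ge1$ to $1$. By \eqref{lower}, for every ball $B$ of radius $1/\rho$,
\begin{equation}\label{scaleK}
\|P_{\le4K}(v\bar w)\|_Y^2+\rho\int_B\|\nabla P_{\le4K}(v\ov{w^y})\|_2^2\,dy\lesssim K.
\end{equation}
Let $k_\rho$ be the kernel of $P_{\le\rho}$. Summing over dyadic $K$ gives
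\begin{equation}\label{avg}
\int|k_\rho(y)|\,\|P_{>N}(v\ov{w^y})\|_2^2\,dy\lesssim\rho(N^{-1}+N^{-2}).
\end{equation}

By \eqref{scaleK}, frequencies below $K_0=e^{C'M}$ contribute $O(M)$ to $\|v\bar w\|_X^2$. For the remaining frequencies, \eqref{exotic} and Bernstein's inequality give
$$\|v-\cL v\|_{8,4}\lesssim\|V\|_{2,8/3}\|v\|_{8,8/3}\le e^{CM},$$
and likewise for $w$. If $C'$ is large, \eqref{pot} and Lemma \ref{restr} give $\|P_{>K_0}(v\bar w)\|_2\lesssim1+\|\cL v\|_4\|\cL w\|_4$. This proves \eqref{bil1} for these waves.

\emph{Step 2.} Let $V,V'$ be any admissible potentials. By transfer, \eqref{bil1} holds on $\cV(P_{\le1}V)\times\cV(P_{\le1}V')$. So does \eqref{avg}, after adding $e^{-M}$ on the right and replacing $\lesssim$ by $\la$. A $V$-wave $v$ of unit mass has finite norm in $\cV(P_{\le1}V)$. By \eqref{dual}, that norm satisfies $\|v\|\le C+M^C\delta\|v\|$, so it is $O(1)$. Both estimates therefore hold for $V$-waves and $V'$-waves. A second transfer gives them on $\cV(V)\times\cV(V')$.

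\emph{Step 3.} If $\mathfrak k$ is the kernel of $P_{>N}^2$, then
$$\|P_{>N}(v\bar w)\|_2^2=\int\langle v\ov{v^y},w\ov{w^y}\rangle_{L^2_{t,x}}\,d\mathfrak k(y).$$
Split $w\ov{w^y}$ with $P_{\le\rho}+P_{>\rho}$. The first part contributes exactly the integral in \eqref{avg}, with $k_\rho$ in place of $|k_\rho|$. The second is estimated by \eqref{bil1}. This proves \eqref{bil2}.
\end{proof}

\begin{cor}
Let $V$ be admissible and $\|v\|_{\cV(V)},\|\psi\|_{\cV(V)}\le1$. Then
\begin{gather}
\Big|\iint\big(\chi(D)(Vv)-V\chi(D)v\big)\bar\psi\Big|\la\delta\int(1+|y|)\,d|\check\chi|(y),\label{comm}\\
\|\psi\|_{M,p_M}\lesssim1,\qquad\|g\psi\|_2\lesssim\|g\|_{p_M,M}\la\|g\|_\cS.\label{endpt}
\end{gather}
If $\|g\|_\cS\le1$ and $[g]\le\kappa$, where $e^{-M}\le\kappa\le1$, then
\begin{equation}\label{diffuse}
\|g\bar\psi\|_X\la\kappa^{1/60}.
\end{equation}
\end{cor}
\begin{proof}
The commutator equals $\int(V^y-V)v^y\,d\check\chi(y)$, and $\|V^y-V\|_{X^*}\lesssim(1+|y|)\delta$. So \eqref{comm} follows from \eqref{bil1}. For \eqref{endpt}, interpolate between $\|\psi\|_{\infty,2}\le1$ and $\|\psi\|_4\le e^M$. For \eqref{diffuse}, split at $N=\kappa^{1/30}$. Use \eqref{endpt} for the low frequencies. For the high frequencies use \eqref{bil2} with $w=g$, $V'=0$ and $\rho=N^3$, followed by Lemma \ref{restr}.
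\end{proof}

\subsection{Almost conservation of the energy of a cluster}
The next proposition is the only place where the defocusing sign is used. It is important that its second conclusion loses no power of $M$.

\begin{prop}\label{energy}
Let $V$ be admissible. Let $w_i$ be at most $M^3$ $V$-waves of mass at most $2M$, with $\hat w_i(a)$ supported in $B(\xi_i,10)$ and $|\xi_i-\xi_n|\ge\eps^{-2}$ for $i\ne n$. Suppose that $\cE\ge\delta^{20}$ and
$$\Big\|V-\big|\sum w_i\big|^2\Big\|_X\la\eps,\qquad\|(D-\xi_i)w_i(a)\|_{L^2}^2+\|w_i(a)\|_{L^4}^4\le\cE .$$
Then for all $t\in I$ and $0<r\le1$,
$$\|V\|_X^2\la\cE^{1/2},\qquad\int_{|\xi-\xi_i|\ge r}|\hat w_i(t)|^2d\xi\lesssim\cE/r^2 .$$
\end{prop}

\begin{proof}
Put $w_{i,N}=\varphi((D-\xi_i)/N)w_i$ and $\alpha(N)=\max_i\|w_i-w_{i,N}\|_{\cV(V)}$. By \eqref{dual} and \eqref{comm}, $\alpha(N)\la\delta$ for $N\ge10$.

Let $N\sim\delta^{-2}$. Apply \eqref{bil2} to $w_{i,10}$ with $\rho=40$, and to $w_{i,N}$ with $\rho=4N$. In both cases the supremum vanishes. With \eqref{bil1} we obtain, for $\psi$ of unit $\cV$ norm and $n\ne i$,
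\begin{equation}\label{gain}
\|P_{>N}(w_{i,N}\bar\psi)\|_2\la\delta,\qquad\sup_y\|w_{i,N}\ov{w_{n,N}^y}\|_2\la\delta^{199}.
\end{equation}
Therefore
$$\|P_{>4N}V\|_2\le\Big\|V-\sum|w_{i,N}|^2\Big\|_X\la\alpha(N)+\delta^{199}.$$

Fix $i$, and make $\xi_i=0$ by a Galilean transformation. The function $P_{>100N}w_i$ has zero data. Its forcing term is the commutator of $P_{>100N}$ with $V$, applied to $w_i$. In \eqref{dual}, the part $w_i-w_{i,N}$ contributes $\la\delta\alpha(N)$, by \eqref{comm}. The part $w_{i,N}$ contributes $\iint P_{>4N}V\cdot P_{>N}(w_{i,N}\ov{P_{>100N}\psi})$. Hence
$$\alpha(100N)\le\delta^{1/2}\big(\alpha(N)+\delta^{199}\big).$$
After $400$ iterations we have $N\sim\delta^{-2}$ with $\alpha(N)\le\delta^{199}$. We fix this $N$.

Let $\tilde V=P_{\le4N}V$, and let $w$ be the $\tilde V$-wave with data $w_i(a)$. It is smooth in $x$. Put $e=w-w_{i,N}$. By \eqref{dual} and \eqref{bil1},
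$$\|e\|_{\cV(V)}\la\delta^{199},\qquad\|\nabla^lw\|_{\cV(\tilde V)}\la N^l\quad(l\le2).$$
Write $\tilde V=|w|^2+W+W'$, where $W'=\sum_{n\ne i}|w_{n,N}|^2$. Let $W_0=|w|^2-|w_{i,N}|^2$. Both $W$ and $W_0$ have $X$ norm $\la\delta^{199}$, and their second derivatives have $X$ norm $\la N^2$. By interpolation,
\begin{equation}\label{Wsmall}
\|\nabla W\|_{X^*}+\|W\|_Y+\|W_0\|_Y\le\delta^{90}.
\end{equation}

We now use the identity
$$\frac d{dt}\int\Big(|\nabla w|^2+\frac12|w|^4\Big)=-2\int\nabla(W+W')\cdot j(w).$$
After integration in time, $W$ contributes $\la N\delta^{90}$. For $W'$ write
$$j(w)=j(w_{i,N})+\operatorname{Im}\big(\bar e\nabla w-e\nabla\ov{w_{i,N}}+\nabla(e\,\ov{w_{i,N}})\big).$$
Since $W'$ has frequencies $O(N)$, the terms containing $e$ contribute $\la N^2\delta^{199}$. So does the first term, by Cauchy--Schwarz and the second bound in \eqref{gain}. Thus $\|\nabla w\|_{\infty,2}^2\le2\cE$. Since $\|w-w_i\|_{\infty,2}\la\delta^{199}$, the second conclusion follows.

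Finally, apply \eqref{mor} with $f_1=f_2=w$. The part $|w|^2$ of the potential contributes $\int\!\iint|w(x)|^4|w(x')|^2/|x-x'|\ge0$. The remainder is at most a constant times
$$M\Big(\|W\|_Y\||w|^2\|_Y+\|W'\|_Y\|W_0\|_Y+\iint|\nabla W'||w_{i,N}|^2\Big)\le\delta^{50},$$
by \eqref{gain} and \eqref{Wsmall}. So $\||w|^2\|_Y^2\la\cE^{1/2}$. Summing over $i$ gives the first conclusion.
\end{proof}

\section{Frequency regions of small mass}

Throughout this section we assume $\A(m,T)$ with $T\le e^{\sqrt M}$. Put
\begin{equation}\label{param}
H=T^{C_1},\quad\eta=H^{-C_2},\quad\Theta=\eta^{-C_3},\quad q=\big\lceil e^{\sqrt{\log M}}\big\rceil,\quad\Lambda=\Theta^{10q}.
\end{equation}
Here $C_1,C_2,C_3$ are large absolute constants, chosen in this order. Exponents in expressions $H^C$ do not depend on $C_2$ or $C_3$, and those in $\eta^{-C}$ do not depend on $C_3$. We fix a $\Lambda^{-1}$-solution $(u,V)$ on $I$, of mass at most $M$, with $\|V\|_X\le\delta$.

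To cover frequency space by finitely many regions, we work on a torus $\T=\R^2/\ell\Z^2$ with $\eps^{-4}\le\ell\le2\eps^{-4}$. Functions on $\T$ are periodic Fourier multipliers. A smooth bump $\chi$ adapted to a ball of radius $r\lesssim1$ in $\T$ satisfies $\int(1+r|y|)\,d|\check\chi|\lesssim1$. The \emph{mass of $f$ in} a subset of $\T$ is the integral of $|\hat f|^2$ over its preimage. We assume that $\eps\le r\le1$ and that
\begin{equation}\label{light}
u(t)\text{ has mass at most }m\text{ in }B(\xi_0,10r)\subset\T\text{ for all }t\in I.
\end{equation}

\subsection{A random frequency cutoff}

\begin{prop}\label{local}
There is a function $0\le\chi\le1$ on $\T$, equal to $1$ on $B(\xi_0,3r)$ and supported in $B(\xi_0,10r)$, with $\|\check\chi\|\lesssim M^2$, such that the following holds. Put $v=\chi(D)u$ and $G=(\Sch)v-F(v)$. Then:
\begin{enumerate}
\item[(i)] $\|v\|_4+\|v\|_{p_M,M}+\|(\Sch)v\|_{2,1}+\sup_s\|\cD_sG\|_4\le H$.
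\item[(ii)] $I$ can be divided into at most $\eps^{-C}$ \emph{basic} intervals $J$ such that $\|1_J\cD_sG\|_4\le M^{-1}$ for $s\in J$.
\item[(iii)] For each $s\in I$ there is $E\subset I$ with $|E|\le\eta^{-C}$ and $\|1_{E^c}\cD_sG\|_4\le\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho_0\sim e^{-3M}$ be dyadic. Let $\chi$ be the indicator of the square with center $\xi_0+\xi_*$ and side $8r$, mollified at scale $\rho_0$. We will choose $|\xi_*|\le r/2$. Summing its Fourier coefficients gives $\|\check\chi\|\lesssim\log^2(\ell/\rho_0)\lesssim M^2$.

Apart from $\chi(D)((V-|u|^2)u)$, the term $G$ is trilinear in $u,\bar u,u$, with symbol
\begin{equation}\label{symbol}
\chi(\xi_1-\xi_2+\xi_3)-\chi(\xi_1)\chi(\xi_2)\chi(\xi_3).
\end{equation}
Put $\varphi_\rho=\varphi(\cdot/\rho)$, except that $\varphi_{\rho_0}=0$ and $\varphi_2=1$. Let $\varphi_\rho^\pm=\varphi_{2\rho}\pm\varphi_\rho$. The sum of $\varphi_\rho^-(\xi_1-\xi_2)\varphi_\rho^+(\xi_3-\xi_2)$ over dyadic $\rho_0\le\rho\le1$ equals $1$ after symmetrization in $\xi_1,\xi_3$. This decomposes the trilinear term into $O(M)$ pieces $G_\rho$.

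For $\rho<1$, let $\beta_\rho$ be the indicator of the $10\rho$-neighborhood of the boundary of the square. Let $\beta_1=1$. On the support of the piece $G_\rho$, the symbol \eqref{symbol} vanishes unless $\beta_\rho(\xi_2)=1$. Hence
\begin{equation}\label{Grho}
G_\rho=\int\big(\chi(D)(\Gamma_yu^y)-\Gamma_y'v^y\big)\,d\check\varphi_\rho^+(y),
\end{equation}
where $\Gamma_y=\varphi_\rho^-(D)(u\,\ov{\beta_\rho(D)u^y})$ and $\Gamma'_y=\varphi_\rho^-(D)(v\,\ov{\beta_\rho(D)v^y})$. Set
$$\gamma_\rho(t)=\int\big(\|\Gamma_y(t)\|_{L^2}+\|\Gamma_y'(t)\|_{L^2}\big)\,d|\check\varphi_\rho^+|(y).$$

We average over $\xi_*$. If $\alpha(\xi)=\sum\alpha_ye^{-iy\cdot\xi}$ on $\T$, then $\alpha(D-\xi_*)u=\sum\alpha_ye^{iy\cdot\xi_*}u^y$. By Parseval's identity in $\xi_*$ and Young's inequality, the mean over $\xi_*\in\T$ of $\|\varphi_\rho^-(D)(\alpha(D-\xi_*)u\,\ov{\beta(D-\xi_*)u^y})\|_2^2$ is at most
\begin{equation}\label{parseval}
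\|\check\alpha\|^2\cdot\frac1{|\T|}\int_\T|\beta|^2\cdot\sup_{y'}\|\varphi_\rho^-(D)(u\ov{u^{y'}})\|_2^2.
\end{equation}
For $\Gamma_y$ and $\Gamma_y'$, the first factor is $\la1$ and the second is $O(\rho)$. The third is $\la\rho^{-1}$. This follows from \eqref{bil1} if $\rho>\rho_0$, and from $\|u\|_4^2\le2e^M$ if $\rho=\rho_0$. Thus, for most $\xi_*$ with $|\xi_*|\le r/2$,
\begin{equation}\label{gamma}
\|\gamma\|_{L^2}\le\eps^{-C},\qquad\text{where }\gamma(t)=\|(V-|u|^2)(t)\|_{L^2}+\sum_\rho\gamma_\rho(t).
\end{equation}

By \eqref{Grho}, H\"older's inequality and \eqref{endpt}, for every interval $J$,
$$\|1_JG\|_{2,1}+\|1_JG\|_{p_M',M'}\la\|\gamma\|_{L^2(J)}.$$
With the Strichartz estimates this gives (ii). Next divide $I$ into $T^C$ intervals on which $\gamma$ is small enough for the second part of Lemma \ref{approx}. Its mass hypothesis holds by \eqref{light}. We get $\|v\|_4\le T^C$, and (i) follows.

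For (iii), first carry out the construction with a square of side $12r$. This gives a function $v^+$ with $\|v^+\|_4\le T^C$. Now return to the smaller square. For $\rho\le r/100$ and $|\xi_*|\le r/2$, we may replace $u$ by $v^+$ in $\Gamma_y$ and $\Gamma_y'$. The third factor in \eqref{parseval} is then at most $T^C$. So we can choose $\xi_*$ such that \eqref{gamma} holds and also $\|\gamma_\rho\|_{L^2}\le\rho^{1/2}H^C$ for every $\rho$.

Let $R=\cD_s\sum_{\rho\ge\eta^4}G_\rho$. Then $\|\cD_sG-R\|_4\le\eta/2$. The set $E=\{t:\|R(t)\|_{L^4}^4>1/\tau\}$ has measure at most $H^C\tau$. We work on $[s,b]$; the interval $[a,s]$ is symmetric. For $g=\cD_b(1_{E^c}F(R))$ we have $\|g\|_\cS\le H^C$, and $[g]\le H^C\tau^{-1/8}$ by \eqref{low}. For $\rho>\rho_0$, the functions $\Gamma_y,\Gamma_y'$ have frequencies at least $\rho$. So duality, \eqref{Grho} and \eqref{diffuse} give
$$\|1_{E^c}R\|_4^4\le\sum_{\rho\ge\eta^4}\Big|\iint G_\rho\bar g\Big|\le H^C\eta^{-2}\tau^{-1/480}\qquad(1\le\tau\le e^M).$$
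Taking $\tau=\eta^{-C}$ proves (iii).
\end{proof}

\subsection{Separation of time scales}
We keep the function $v$ just constructed. Call an interval $J$ \emph{$(\tau,\tau')$-clean} if there is a set $E$ with $|E|\le\tau$ and $[1_{J\setminus E}v]_{\tau'}\le M^{-1/2}$. This says that $v$ is small on time scales between $\tau$ and $\tau'$. The induction hypothesis allows us to extend such a range of scales.

\begin{lem}\label{cut}
Let $\tau\ge1$ and $\tau'\ge\Theta\tau$. Suppose $\cL_{s_0}u$ is $\tau'^{-1/2}$-diffuse on $J$, where $a\le s_0\le\min J$. Let $J'$ be $J$ with an initial segment of length $\Theta\tau'$ removed.
\begin{enumerate}
\item[(a)] If $J$ is $(\tau,\Theta\tau)$-clean, there is $E'$ with $|E'|\le\Theta\tau$ and $[1_{J'\setminus E'}v]_{\tau'}\lesssim M^{-1}$.
\item[(b)] If $J$ lies in a basic interval and $(\tau,\tau')=(1,\Theta)$, then $[1_{J'}v]_\Theta\lesssim M^{-1}$.
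\end{enumerate}
The same statements hold with time reversed.
\end{lem}

\begin{proof}
Assume $J'$ is nonempty. By Lemma \ref{good}, Proposition \ref{local}(i) and \eqref{bracket}, the removed segment contains a time $s$ with the following property. On $J\cap[s,\infty)$, where we work from now on,
\begin{equation}\label{seed}
\cL_sv=g+h,\qquad[g]_{\tau'}\le T^{-1},\qquad\|h\|_{\infty,2}\le\eps,
\end{equation}
with free waves $g,h$. We will remove the short time scales from $v$, and then correct what is left to an accurate solution of \eqref{nls}.

For (a), let $E$ be the exceptional set of $J$, and put
$$R=\cD_s(1_EF(v)+G),\qquad w=v-R=\cL_sv+\cD_s(1_{E^c}F(v)).$$
Both have $L^4$ norm at most $H^C$. By \eqref{exotic}, $n(t)=\|\cD_s(1_EF(v))(t)\|_{L^4}$ satisfies $\int n^3\le B$, where $B=CH^9\tau^{1/4}$. The set where $n>\eta^4/B$ has measure at most $B^4\eta^{-12}$, and $\int n^4\le\eta^4$ on its complement. Combining this with Proposition \ref{local}(iii), we find $E'\supset E$ with
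$$|E'|\le\Theta^{1/4}\tau,\qquad\|1_{E'^c}R\|_4\le2\eta .$$

Split $1_{E^c}v$ according to whether $\|v(t)\|_{L^4}^4>(\Theta\tau)^{-1}$. The upper part has $L^4$ norm at most $M^{-1/2}$, and \eqref{low} applies to the lower part. So, with $\tau_1=\Theta^{1/2}\tau$,
$$[w]_{\tau_1}\lesssim\eps+M^{-3/2}+H^3\Theta^{-1/16}\lesssim M^{-1}.$$
Let $w_1$ be the restriction of $w$ to the times where $\|w(t)\|_{L^4}^4>1/\tau_1$. Then $\|w_1\|_4\lesssim M^{-1}$.

We have $(\Sch)w=F(w)-e$, where $e=F(w)-1_{E^c}F(v)$ satisfies
$$\|1_{E'}e\|_{4/3}\lesssim M^{-3/2},\qquad\|1_{E'^c}e\|_{4/3}\le H^C\eta .$$
By contraction in $L^4$, solve
$$\zeta=\cD_s\big(F(w_1+\zeta)-F(w_1)+1_{E'}e\big).$$
Then $\|\zeta\|_4\lesssim M^{-3/2}$, and \eqref{exotic} gives $\|\zeta\|_{3,4}\lesssim|E'|^{1/12}$. For $\tilde v=w+\zeta$,
$$(\Sch)\tilde v-F(\tilde v)=\big(F(w)-F(w+\zeta)+F(w_1+\zeta)-F(w_1)\big)-1_{E'^c}e .$$
The expression in parentheses is $O(|w-w_1||\zeta|(|w|+|\zeta|))$. Moreover
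$$\|(w-w_1)\zeta\|_2\le\|w-w_1\|_{6,4}\|\zeta\|_{3,4}\le H^C(|E'|/\tau_1)^{1/12}\le\eta .$$
So $\tilde v$ solves the cubic equation with an error of size $H^C\eta$ in $L^{4/3}$, and $\tilde v(s)=v(s)$ has mass at most $m$. By Lemma \ref{approx}, \eqref{seed} and the rescaled form of $\A(m,T)$, we get $[\tilde v]_{\tau'}\lesssim M^{-1}$. Since $v=\tilde v-\zeta+R$, this proves (a).

For (b), suppose $[1_{[s,t]}v]_\Theta\le M^{-1/2}$. Run the argument on $[s,t]$ with $E$ empty. Then $\|R\|_4\le M^{-1}$ by Proposition \ref{local}(ii), so $[1_{[s,t]}v]_\Theta\lesssim M^{-1}$. Continuity in $t$ finishes the proof.
\end{proof}

Applying Lemma \ref{cut} to the basic intervals one after another would lose a power of $\Theta$ for each of them. If the free evolutions from both sides are diffuse, we can bisect instead.

\begin{lem}\label{bisect}
There is $\tau_*$ with $1\le\tau_*\le\Lambda\Theta^{-4}$ such that the following holds. If $J=[a_1,b_1]\subset I$, and both $\cL_au$ and $\cL_{b_1}u$ are $\Lambda^{-1}$-diffuse on $J$, then $J$ shortened by $\Theta^3\tau_*$ at each end is $(\tau_*,\Theta\tau_*)$-clean.
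\end{lem}
\begin{proof}
Choose $n\lesssim\log M$ so that there are at most $2^n$ basic intervals. Let $\tau_j=\Theta^{4j}$ and $\tau_*=\tau_n$. We show by induction on $j\le n$ that a subinterval of $J$ covered by $2^j$ basic intervals is $(\tau_j,\Theta\tau_j)$-clean after being shortened by $\Theta^3\tau_j$ at each end. For $j=0$ this is Lemma \ref{cut}(b).

For the inductive step, divide the subinterval into two parts, each covered by $2^j$ basic intervals, and shorten both. Apply Lemma \ref{cut}(a) with $\tau=\tau_j$ and $\tau'=\Theta\tau_{j+1}$, forward in time on the left part and backward in time on the right part. At each outer end we have removed a length $\Theta^3\tau_j+\Theta^2\tau_{j+1}\le\Theta^3\tau_{j+1}$. The middle gap and the two exceptional sets have total measure at most $2\Theta^3\tau_j+2\Theta\tau_j\le\tau_{j+1}$. On what remains, $[v]_{\tau'}\lesssim M^{-1}$.
\end{proof}

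\subsection{Decoupling}
Call $J=[a_1,b_1]$ \emph{tame} if $\|1_JV\|_{X_{1/\Lambda}}\le\delta$, or if $\cL_{b_1}u$ is $\Lambda^{-1}$-diffuse on $J$. We use the following hypothesis.

\medskip
\noindent\textbf{(H)} There is $\sigma\ge\Lambda$ such that $\cL u=g+h$ is $\sigma^{-1}$-diffuse on $I$, and such that $I$ is covered, up to a set of measure $\sigma$, by at most $q$ disjoint tame subintervals.

\begin{prop}\label{decouple}
Assume \eqref{light} and {\rm(H)}. Let $\omega$ be a smooth bump adapted to $B(\xi_0,r)\subset\T$, and let $z$ be the $V$-wave with $z(a)=\omega(D)g(a)$. Then $\|z\bar\psi\|_X\le\eta^{1/2}$ whenever $\|\psi\|_{\cV(V)}\le1$.
\end{prop}

\begin{proof}
Let $J_1,\dots,J_q$ be the tame intervals in increasing order; some may be empty. Each is $(\tau_*,\Theta\tau_*)$-clean after being shortened by $\sigma$ at each end. This follows from the rescaled form of \eqref{third} for the first kind of tame interval, and from Lemma \ref{bisect} for the second.

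Put $\theta_i=\sigma\Theta^{5(q+1-i)}$ for $0\le i\le q+1$, so that $\theta_i\le\sigma^2$. Apply Lemma \ref{cut}(a) to the shortened $J_i$ with $\tau'=\theta_i$. We find that $[v]_{\theta_i}\lesssim M^{-1}$ on $J_i$, outside an initial segment $A_i$ and a further set of measure at most $2\sigma$. Let $A_{q+1}$ be the union of these further sets with $I\setminus\bigcup J_i$. Then $|A_i|\le2\Theta\theta_i$ for $1\le i\le q+1$.

Set
$$E=\bigcup A_i,\qquad V'=1_{E^c}P_{\le\eta}|v|^2,$$
and let $\tilde z$ be the $V'$-wave with data $z(a)$. Before the end of $A_i$, the potential $V'$ vanishes outside the retained parts of $J_1,\dots,J_{i-1}$. So Lemma \ref{slow} applies up to that time, with $\tau'=\theta_{i-1}$ and $\tau=2\Theta\theta_i$. For $i=q+1$ it applies on all of $I$. Since $[g]_{\theta_0}\lesssim\sigma^{-1/2}$, we get
\begin{equation}\label{ztilde}
\|1_E\tilde z\|_4+[\tilde z]\le H^C\Theta^{-1/2},\qquad\|\tilde z\|_\cS\le H^C.
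\end{equation}

Let $\chi'$ be a smooth bump equal to $1$ on $B(\xi_0,r)$ and supported in $B(\xi_0,2r)$. Then $z'=\chi'(D)\tilde z$ satisfies \eqref{ztilde} and $z'(a)=z(a)$. By \eqref{diffuse},
\begin{equation}\label{zprime}
\|z'\bar\psi\|_X\le\eta^2
\end{equation}
for every $\psi$ of unit $\cV$ norm with respect to any admissible potential. By \eqref{bil1}, it now suffices to prove $\|z'-z\|_{\cV(V)}\le H^C\eta$. We have
\begin{multline*}
(\Sch-V)z'=\int(V'^y-V')\tilde z^y\,d\check\chi'(y)-(V-|u|^2)z'\\
-1_E(P_{\le\eta}|v|^2)z'-(P_{>\eta}|u|^2)z'-P_{\le\eta}(|u|^2-|v|^2)\,z'.
\end{multline*}
We pair these five terms with $\psi$ as in \eqref{dual}, and bound each pairing by $H^C\eta$.

For the first two terms use \eqref{endpt}, together with $\|V'^y-V'\|_2\lesssim\eta|y|H^2$ and $\|V-|u|^2\|_2\le\Lambda^{-1}$.

The third pairing is $\lesssim\sup_y\|v^y\psi\|_2\|v\|_4\|1_Ez'\|_4$. Here use \eqref{endpt}, Proposition \ref{local}(i) and \eqref{ztilde}.

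For the fourth use $\|P_{>\eta}|u|^2\|_{X^*}\le\eta^{-1}$ and \eqref{zprime}.

For the fifth, write $|u|^2-|v|^2$ as the sum of $f_1\ov{f_2}$ over the pairs $(f_1,f_2)=(u-v,u)$ and $(v,u-v)$. Only frequencies of $f_2$ within $2\eta$ of the support of $1-\chi$ contribute. These lie at distance at least $r/2$ from the frequencies of $z'$. So the pairing is a sum of two terms
$$\int k_\eta(y)\iint P_{>r/4}(z'\ov{f_2^y})\cdot f_1^y\bar\psi\,dx\,dt\,dy,$$
where $k_\eta$ is the kernel of $P_{\le\eta}$. The $f_n$ are sums of translates of $u$. By \eqref{zprime} and \eqref{bil1}, each term is $\la\eta^2/r$.
\end{proof}

\section{Proof of the main theorem and comments on further refinements}

We continue to assume $\A(m,T)$ with $T\le e^{\sqrt M}$, and we keep the parameters \eqref{param}. Let $L=\eps^{-4}$, and let $c_0$ be a small absolute constant.

\subsection{Concentration requires radiation}

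\begin{prop}\label{gap}
Let $(u,V)$ be a $\Lambda^{-1}$-solution of mass at most $M$ which satisfies $\|V\|_X\le\delta$ and {\rm(H)}. Suppose that $\mu=|\hat u(a)|^2d\xi$ satisfies
\begin{equation}\label{gapcond}
\mu\otimes\mu\big\{L^{-1}\le|\xi-\xi'|\le10L\big\}\le(c_0m)^2 .
\end{equation}
Then $\|V\|_X<\delta$.
\end{prop}

\begin{proof}
If $|I|\le1$, then $\|\cL u\|_4\lesssim\eps$, and the Strichartz estimates and continuity give $\|V\|_2\lesssim\eps$. So assume $|I|\ge1$.

\emph{Step 1: the clusters.} Call $\xi$ heavy if $\mu(B(\xi,1/L))>c_0m$. Choose a maximal $3/L$-separated set of heavy points $\xi_i$. There are at most $M^3$ of them, and by \eqref{gapcond} they are $9L$-separated. Let $\nu$ be the restriction of $\mu$ to the complement of the balls $B(\xi_i,3/L)$. This complement contains no heavy point.

Choose $\ell\in[L,2L]$ uniformly at random, and let $\mathcal N$ be the $100$-neighborhood of $\ell\Z^2\setminus\{0\}$. Any fixed vector lies in $\mathcal N$ with probability $O(1/L)$, as one sees from its larger coordinate. By Markov's inequality we can fix $\ell$ so that the $\xi_i$ are $100$-separated in $\T$, and
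\begin{equation}\label{generic}
\sum_i\mu(\xi_i+\mathcal N)+\mu\otimes\mu\{\xi-\xi'\in\mathcal N\}\le\eps^2 .
\end{equation}
If $B$ is the preimage of a ball of radius $10$ in $\T$, then $\nu(B)^2\le c_0m\,\nu(B)+(c_0m)^2+\eps^2$. Therefore
\begin{equation}\label{nu}
\nu(B)\le2c_0m .
\end{equation}

Let $\Omega_r=\T\setminus\bigcup B(\xi_i,r)$, and consider the statement
$$(*)_r\qquad u(t)\text{ has mass at most }m\text{ in }B\cap\Omega_r,\text{ for all }t\in I\text{ and all unit balls }B\subset\T .$$
By \eqref{dual} and \eqref{comm}, if $\chi$ is a smooth bump at unit scale, then $\|\chi(D)u(t)\|_{L^2}$ varies by $\la\delta$. Together with \eqref{nu} this proves $(*)_1$.

\emph{Step 2: the energy of the clusters.} Suppose $(*)_r$ holds, with $\delta^5\le r\le1$. Let $w_i$ be the $V$-wave with data $\varphi((D-\xi_i)/2r)g(a)$. Let $\omega$ be $1$ minus the sum of the periodizations of these cutoffs, and let $z$ be the $V$-wave with data $\omega(D)g(a)$. By \eqref{generic}, the $V$-wave $u-z-\sum w_i$ has $L^2$ norm $O(\eps)$.

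The function $\omega$ is a sum of $\eps^{-C}$ smooth bumps adapted to balls of radius $r/20$ whose tenfold dilates lie in $\Omega_r$. By $(*)_r$, Proposition \ref{decouple} applies to each of them. So $\|z\bar\psi\|_X\le\eps\|\psi\|_{\cV(V)}$, and \eqref{bil1} gives
$$\Big\|V-\big|\sum w_i\big|^2\Big\|_X\la\eps .$$

For $|t|\le1$, the kernel of $\varphi((D-\xi_i)/2r)e^{-it\Delta}$ is bounded in $L^1$. Hence $\|w_i(a)\|_{L^4}\lesssim[g]\le\Lambda^{-1}$. Also, by \eqref{nu},
$$\|(D-\xi_i)w_i(a)\|_{L^2}^2\lesssim(c_0m+\eps^2)r^2+ML^{-2}.$$
So Proposition \ref{energy} applies with $\cE=Cc_0mr^2$. It gives
\begin{equation}\label{Vr}
\|V\|_X^2\la r,
\end{equation}
and it shows that each $w_i(t)$ has mass $O(c_0m)$ in $\Omega_{r/2}$.

\emph{Step 3: iteration.} Fix a unit ball $B\subset\T$. By \eqref{comm} and \eqref{nu}, $z(t)$ has mass $O(c_0m)$ in $B$. By \eqref{comm} again, $w_i(t)$ has mass $\la\delta^2$ outside $B(\xi_i,20)$, and $B$ meets at most one of these balls. So $u(t)$ has mass $O(c_0m)$ in $B\cap\Omega_{r/2}$. For small $c_0$ this proves $(*)_{r/2}$. We may therefore continue until $r\sim\delta^5$, and then \eqref{Vr} gives $\|V\|_X<\delta$.
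\end{proof}

\subsection{Counting the radiation}

\begin{lem}\label{bessel}
Let $f$ be a free wave of mass at most $M$, and let $\kappa\le\eps$. Suppose $J_1,\dots,J_N$ are intervals at mutual distance at least $\kappa^{-100}$, and $f$ is $\kappa$-diffuse on none of them. Then $N<\eps^{-3}$.
\end{lem}
\begin{proof}
Suppose $N=\lceil\eps^{-3}\rceil$. Identify free waves with their data in $L^2$, and let $h_i$ minimize the convex functional
$$\|h\|_{L^2}^2+M\kappa^{-8}\|1_{J_i}(f-h)\|_{8,4}^8 .$$
Put $g_i=f-h_i$. Comparison with $h=f$ gives $\|1_{J_i}g_i\|_{8,4}\le\kappa$, so $\|h_i\|_{L^2}>\eps$. The Euler--Lagrange equation reads
$$h_i=\int_{J_i}e^{-it\Delta}\Phi_i\,dt,\qquad\Phi_i=4M\kappa^{-8}\|g_i(t)\|_{L^4}^4F(g_i).$$
It implies $\operatorname{Re}\langle g_i,h_i\rangle\ge0$. So the unit vectors $e_i=h_i/\|h_i\|_{L^2}$ satisfy $\operatorname{Re}\langle f,e_i\rangle\ge\eps$.

Also $\|1_{J_i}\Phi_i\|_{8/7,4/3}\le4M/\kappa$. The $L^{4/3}\to L^4$ dispersive estimate and Young's inequality give $|\langle e_i,e_n\rangle|\lesssim\eps^{-2}M^2\kappa^{23}$ for $i\ne n$. Hence $N\eps\le M^{1/2}\|\sum e_i\|_{L^2}\le(2MN)^{1/2}$, which is false.
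\end{proof}

\begin{prop}\label{step}
Suppose $\A(m,T)$ holds, $T\le e^{\sqrt M}$, and $m\le km\le M$. Then $\A(km,T')$ holds with
$$\log T'\le e^{C\sqrt{\log M}}(k^2+\log T).$$
\end{prop}

\begin{proof}
Let $n_0\lesssim\sqrt{\log M}$ be the least integer with $q^{n_0}\ge\eps^{-3}$. For $0\le n\le n_0$ put
$$K=\Lambda L^{3k^2/c_0^2},\qquad\lambda_n=K^{n-n_0},\qquad\kappa=K^{-2n_0},\qquad\sigma_n=\kappa^{-100^{n+1}}.$$
The number $T'=\sigma_{n_0}$ has the required size. Suppose $(u,V)$ is a counterexample to $\A(km,T')$. By decreasing $b$, we may assume $\|V\|_X=\delta$.

By \eqref{density}, the function $\|Vu(t)\|_{L^1}$ has norm $\la1$ in $L^2+L^3$. By Lemma \ref{good}, every subinterval of length $\sigma\ge\sigma_0$ contains a time $s$ with
\begin{equation}\label{sgood}
[1_{t>s}(\cL_su-\cL_au)]+[1_{t<s}(\cL_su-\cL_bu)]\le\sigma^{-1/10}.
\end{equation}
Call an interval \emph{radiating} if $\cL_bu$ is not $\kappa$-diffuse on it. We prove the following by induction on $n$, for $1\le n\le n_0$.

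\smallskip
\emph{Claim.} If $J=[s,s']\subset I$, if $\cL_su$ is $2\sigma_n^{-1/10}$-diffuse on $J$, and if $\|1_JV\|_{X_{\lambda_n}}\ge\delta$, then $J$ contains $q^n$ radiating intervals at mutual distance at least $\sigma_0$.
\smallskip

For $n=n_0$ and $J=I$, this contradicts Lemma \ref{bessel}.

To prove the claim, let $\mu=|\hat u(s)|^2d\xi$. Consider the sets $\{\lambda/L\le|\xi-\xi'|\le10L\lambda\}$ for $\lambda=\lambda_nL^{-3j}$, $0\le j\le k^2/c_0^2$. They are disjoint, and $\mu\otimes\mu$ has total mass at most $(km)^2$. So for some $\lambda\in[\Lambda\lambda_{n-1},\lambda_n]$, condition \eqref{gapcond} holds after rescaling $\lambda$ to $1$. The $X_\lambda$ norm increases as $\lambda$ decreases. We may therefore decrease $s'$ so that
\begin{equation}\label{equal}
\|1_JV\|_{X_\lambda}=\delta .
\end{equation}

Let $\sigma=\sigma_{n-1}$. In each interval $[s+2j\sigma,s+(2j+1)\sigma]$ contained in $J$, choose a time $t_j$ satisfying \eqref{sgood}. Call $J'=[t_i,t_j]$ \emph{wild} if it is radiating and $\|1_{J'}V\|_{X_{\lambda/\Lambda}}>\delta$. If $J'$ is not wild, it is tame after rescaling $\lambda$ to $1$. Indeed, if it is not radiating, then $\cL_{t_j}u$ is $2\kappa$-diffuse on it by \eqref{sgood}, and $4\kappa\lambda^{-1/2}\le\Lambda^{-1}$.

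Starting from $t_0$, select the shortest wild interval that begins at the current point. If it ends at $t_j$, restart at $t_{j+1}$. Stop when no selection is possible. Each selected interval, with its last step $[t_{j-1},t_j]$ removed, is a point or is not wild. The same holds for the stretch between the remaining $t_j$ at the end.

Suppose fewer than $q$ intervals are selected. Then $J$ is covered, up to measure $12q\sigma$, by at most $q$ disjoint intervals that are not wild. Since $\lambda\le1$ and $4\lambda^{-1/2}\sigma^{-10}\le\sigma^{-2}$, the rescaled solution on $J$ satisfies (H) with parameter $\sigma^2$. Proposition \ref{gap} then contradicts \eqref{equal}.

So $J$ contains $q$ wild intervals at mutual distance at least $\sigma$. This proves the claim for $n=1$. For $n>1$, each of them satisfies the hypotheses of the claim for $n-1$. This follows from \eqref{sgood}, the diffuseness of $\cL_au$, and $\lambda/\Lambda\ge\lambda_{n-1}$. The claim follows.
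\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $j_0=\lceil(\log M)^{1/4}\rceil$ and $k=M^{2/j_0}$. Start from Lemma \ref{base} and apply Proposition \ref{step} $j_0$ times. For $1\le j\le j_0$ we obtain $\A(k^j/M,T_j)$, with
$$\log T_j\le e^{Cj\sqrt{\log M}}k^2\le\exp\big(C(\log M)^{3/4}\big).$$
For large $M$ the right side is less than $\sqrt M$, so every application is justified. Thus $\A(M,T)$ holds with $T=T_{j_0}$.

Let $u$ be the maximal solution of \eqref{nls}. On any compact interval of existence where $\|u\|_4^2\le e^M$, the pair $(u,|u|^2)$ is a $T^{-1}$-solution. Proposition \ref{count} then gives $\|u\|_4^2\le T^C<e^M/2$. By continuity this bound holds on the whole interval of existence. So $u$ is global and satisfies the stated estimate. \qed

\subsection{Comments on further refinements}\label{comments}
The exponent $\frac34$ balances two losses in Proposition \ref{step}. The term $k^2$ comes from the search for a scale satisfying \eqref{gapcond}. The factor $e^{C\sqrt{\log M}}$ comes from counting the radiation. Reducing the second loss would lower the exponent. However, even if that factor were replaced by a constant, the recursion would give only $\exp\exp(C\sqrt{\log M})$. A polynomial bound therefore seems to need a further idea.

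\end{document}
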